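\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\psd}{\operatorname{rank}_{\mathrm{psd}}}
\newcommand{\cell}{\operatorname{cell}}
\newcommand{\QC}{\operatorname{QC}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\gPR}{$g$-\textsc{PSD Rank}}

\begin{document}
\title{Semidefinite Rank is Hard to Approximate}
\author{Claude}
\date{Autonomous unpublished manuscript}
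\maketitle

\begin{abstract}
The positive semidefinite (PSD) rank of a nonnegative $N\times N$ matrix $M$ is the least $r$ for which $M(x,y)=\operatorname{tr}(A_xB_y)$ with $r\times r$ PSD matrices $A_x,B_y$. Unless NP has randomized quasipolynomial-time algorithms, we show that no such algorithm approximates the PSD rank within $2^{\log^{1-\delta}N}$, for any $\delta>0$. If $\mathrm{NP}\not\subseteq\mathrm{BPP}$, no polylogarithmic factor is achievable in polynomial time, and under the Projection Games Conjecture some factor $N^c$ is not. All three statements follow from one gap-preserving reduction from sparse linear regression. We deduce additive hardness for the number of qubits needed to generate a given bipartite distribution.

Computing the PSD rank exactly was known to be hard. We know of no earlier result that excludes even a constant-factor approximation.
\end{abstract}

\section{Introduction}

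Let $M$ be an $N\times N$ matrix with nonnegative entries. A \emph{PSD factorization of size $r$} assigns to each row $x$ and each column $y$ real symmetric positive semidefinite $r\times r$ matrices $A_x$ and $B_y$ such that $M(x,y)=\ip{A_x}{B_y}:=\operatorname{tr}(A_xB_y)$. The smallest possible size is the \emph{PSD rank}, $\psd(M)$. Suppose that an efficient algorithm is handed $M$ and need not produce any factorization. It has only to estimate $\psd(M)$. How good can the estimate be?

We prove that it must sometimes be very poor. For a function $g\ge1$, the problem \gPR\ is the following.
\begin{itemize}
\item Given: An $N\times N$ matrix $M$ of nonnegative rationals, written in binary.
\item Goal: With probability at least $2/3$, output a number $\rho$ with $\psd(M)\le\rho\le g(N)\cdot\psd(M)$.
\end{itemize}
The case $g=1$ can be solved in exponential time, by deciding one system of polynomial equations for each $r\le N$. The case $g(N)=N$ is trivial.

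We begin with a short argument that contains no complexity theory. It shows that a factorization of size $r$ can ``remember'' only about $r^4$ real numbers. The counting is in the spirit of Gouveia, Robinson and Thomas \cite{GRT}, and we will reuse the first half of the proof.

\begin{theorem}\label{warm}
Let $N=2^d$. For $\psi:\{0,1\}^d\to[0,1]$, consider the nonnegative matrix
\[
M_\psi(x,y)=\|x-y\|^2-(\psi(x)-\psi(y))^2 .
\]
For almost every $\psi$, the number $r=\psd(M_\psi)$ satisfies $(d+3+r^2)^2\ge N$.
\end{theorem}

\begin{proof}
Let $Q(\bz)=\bz^T\mathsf Q\bz$ be any quadratic form on $\R^D$, with $\mathsf Q$ symmetric. Put $\phi(\bz)=(1,\bz,Q(\bz))$ and $\gamma(\bz)=(Q(\bz),-2\mathsf Q\bz,1)$, so that $\ip{\phi(\bz)}{\gamma(\bz')}=Q(\bz-\bz')$. Write $\mathbb S^r$ for the symmetric $r\times r$ matrices. Say that a linear subspace $L\subseteq\R^{D+2}\times\mathbb S^r$ \emph{serves} $\bz$ if there are PSD matrices $A,B$ with
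\[
(\phi(\bz),A)\in L\qquad\text{and}\qquad(\gamma(\bz),-B)\in L^\perp .
\]
Two facts follow from the definition.
\begin{enumerate}
\item[(i)] If the matrix $\big(Q(\bz_x-\bz_y)\big)_{x,y}$ has a PSD factorization of size $r$, then a single $L$ serves every $\bz_x$. Take the span of the vectors $(\phi(\bz_x),A_x)$.
\item[(ii)] If $L$ serves $\bz$ with $A,B$ and serves $\bz'$ with $A',B'$, then $Q(\bz-\bz')=\ip{A}{B'}\ge0$.
\end{enumerate}

Now take $D=d+1$, $Q(x,a)=\|x\|^2-a^2$ and $\bz_x=(x,\psi(x))$. If one $L$ serves all the points of $\psi$ and all those of $\psi'$, then (ii) gives $-(\psi(x)-\psi'(x))^2\ge0$ for each $x$. Thus $L$ determines $\psi$. A subspace $L$ is specified by its orthogonal projection, which has at most $(d+3+r^2)^2$ entries. By (i) and Appendix~\ref{app}, this number bounds the dimension of the semialgebraic set $\{\psi:\psd(M_\psi)\le r\}$. If it is less than $N$, the set has measure zero.
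\end{proof}

Our reduction builds a matrix of this kind in which the amount to be remembered depends on the sparsest solution of a linear system. The main result is as follows. Logarithms are base 2.

\begin{theorem}\label{main}
Suppose that $\mathrm{NP}\not\subseteq\mathrm{BPTime}(n^{\operatorname{polylog}n})$. Then for every $\delta>0$, \gPR\ with $g(N)=2^{\log^{1-\delta}N}$ has no randomized quasipolynomial-time algorithm.
\end{theorem}

Other choices of the underlying proof system give other tradeoffs. The Projection Games Conjecture of Moshkovitz \cite{Mosh} is recalled in Section~\ref{outline}.

\begin{theorem}\label{poly}
Suppose that $\mathrm{NP}\not\subseteq\mathrm{BPP}$. Then for every $c>0$, \gPR\ with $g(N)=(\log N)^c$ has no randomized polynomial-time algorithm. If the Projection Games Conjecture also holds, the same is true with $g(N)=N^c$ for some $c>0$.
\end{theorem}

The problem also has a quantum form. For a distribution $\mathcal D$ on $[N]\times[N]$, let $\QC(\mathcal D)$ be the least $\ell$ such that two parties, holding $\ell$ qubits each of a shared state, can produce an exact sample of $\mathcal D$ by local operations alone.

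\begin{theorem}\label{quantum}
Let $\mathcal D$ be given as a table of rationals. Under the hypothesis of Theorem~\ref{main}, for no $\delta>0$ can $\QC(\mathcal D)$ be estimated within additive error $\log^{1-\delta}N$ in randomized quasipolynomial time. If $\mathrm{NP}\not\subseteq\mathrm{BPP}$, for no $c$ can it be estimated within additive error $c\log\log N$ in randomized polynomial time.
\end{theorem}

\paragraph{Importance and Prior Work.}
The PSD rank of the slack matrix of a polytope is the size of the smallest semidefinite program that projects onto the polytope \cite{GPT,FMPTW}. An approximation algorithm would therefore estimate how compactly a problem can be written as a semidefinite program. Numerical heuristics are in use \cite{VGG}. The survey \cite{survey} asked for the complexity of the PSD rank. Shitov showed that computing it is complete for the existential theory of the reals \cite{Sh17}, and that each fixed value can be tested in polynomial time \cite{Sh18}. These results leave approximation open. Recent hardness results for neighboring quantities, such as deterministic communication complexity \cite{GHM} and Wyner's common information \cite{BV}, do not address it either.

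One difficulty is that a reduction needs lower bounds on the PSD rank that nearly match its upper bounds. The method of Lee, Raghavendra and Steurer \cite{LRS} determines the rank only up to a polynomial. The counting arguments of \cite{BDP,GRT} give the fourth root of the number of parameters. We show that, for suitable matrices, the fourth root is correct up to a constant.

Our starting point is the work of Foster, Karloff and Thaler \cite{FKT} on variable selection. They observed that the cover produced by the reduction of Lund and Yannakakis \cite{LY} on a satisfiable formula is a partition, and so solves a linear system exactly. They then replaced the covering gadget by one that need only resist \emph{linear combinations}. Such a gadget is small, so the gap can be far more than logarithmic. For exact solutions, which are all we need, gaps of this size go back to Arora, Babai, Stern and Sweedyk \cite{ABSS} and Amaldi and Kann \cite{AK}. The passage from covers to linear combinations matters twice below. The coefficients that we extract from a factorization are arbitrary real numbers. Also, the sparsity of linear combinations multiplies under tensor powers, which lets us recover the fourth root.

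Several other ingredients are borrowed. Hirahara \cite{Hir} attached a random table to each share of a secret-sharing scheme, and read the tables through a Nisan--Wigderson design \cite{NW}, to prove hardness of learning programs. Sublemma~\ref{rank} is a linear-algebraic version of his compression argument. Hrube\v{s} \cite{Hru} related the nonnegative rank of a perturbed Hamming distance matrix to circuit size, and Hrube\v{s} and Talebanfard \cite{HT} matched the counting bound for linear programs that separate subsets of the cube. A folding of vectors into matrices similar to Lemma~\ref{facts}(c) appears in \cite{LWW}.

Our results have three limitations. The reduction is randomized, and its entries have polynomially many bits. It concerns exact factorizations only. Finally, we obtain a polynomial factor only under a conjecture.

\section{Proofs of Theorems \ref{main} and \ref{poly}}

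\subsection{Notation and Proof Outline}\label{outline}

We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix. The number of nonzero entries of $\bw$ is $\|\bw\|_0$.

A \emph{projection game} is a bipartite multigraph with edge set $E$, together with alphabets $\Sigma_1,\Sigma_2$ for its two sides and a map $\pi_e:\Sigma_1\to\Sigma_2$ for each edge. A labeling satisfies $e=(u,u')$ if $\pi_e$ sends the label of $u$ to the label of $u'$. The \emph{value} of the game is the largest fraction of edges that a labeling can satisfy.

A \emph{$(k,K)$-system} is an integer linear system $C\bw=\bb$ in $p$ unknowns, with $\bb\ne0$, that is promised to be of one of two kinds.
\begin{enumerate}
\item \emph{Sparse:} some solution $\bw\in\{0,1\}^p$ has $\|\bw\|_0\le k$.
\item \emph{Dense:} every solution $\bw\in\R^p$ has $\|\bw\|_0\ge K$.
\end{enumerate}
We always assume $k<K\le p$. If $K>p$, Gaussian elimination tells the two kinds apart.

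The proof has two steps. The first is the exact case of the reduction in \cite{FKT}.

\begin{proposition}\label{games}
Given a projection game and $0<\epsilon<1$, one can construct in polynomial time a linear system with the following properties, where $k=2|E|$ and $K=\lceil k/\sqrt\epsilon\,\rceil$. It is sparse if the game has value $1$, and dense if the game has value at most $\epsilon$.
\end{proposition}

The second step is the new one. It loses only a constant factor, so any stronger hardness result for $(k,K)$-systems would carry over to the PSD rank.

\begin{proposition}\label{reduction}
A randomized polynomial-time algorithm maps a $(k,K)$-system in $p$ unknowns to an integer $R$ and a nonnegative rational $N\times N$ matrix $M$, with $N=p^{O(1)}$, such that:
\begin{enumerate}
\item If the system is sparse, then $\psd(M)\le49kR$.
\item If the system is dense, then $\psd(M)>KR$ with probability at least $0.99$.
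\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{main} and \ref{poly} assuming Propositions \ref{games} and \ref{reduction}]
SAT on formulas of size $n$ reduces to deciding whether a projection game has value $1$ or value at most $\epsilon$, in each of the following regimes.
\begin{enumerate}
\item[(a)] For every integer $a\ge1$: time $2^{O(\log^{a+1}n)}$ and $\epsilon=2^{-\log^an}$. This is the PCP theorem \cite{ALMSS} with parallel repetition \cite{Raz}.
\item[(b)] For every $a>0$: polynomial time and $\epsilon=(\log n)^{-a}$. This is due to Dinur and Steurer \cite{DS}.
\item[(c)] For some $a>0$: polynomial time and $\epsilon=n^{-a}$. This is the form of the Projection Games Conjecture that we assume.
\end{enumerate}
Apply the two propositions, run an algorithm for \gPR, and compare its output with $KR$. This decides SAT with bounded error whenever $49g(N)\le\epsilon^{-1/2}$.

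In regime (a) we have $\log N=O(\log^{a+1}n)$. The inequality then holds for $g(N)=2^{\log^{1-\delta}N}$ and large $n$, provided $(1-\delta)(a+1)<a$, and the total time is quasipolynomial. In regimes (b) and (c) we have $N=n^{O(1)}$. In (b) the inequality holds for $g(N)=(\log N)^c$ once $a>2c$. In (c) it holds for $g(N)=N^c$ once $c$ is small enough.
\end{proof}

\medskip\noindent\textbf{Proof Outline for Proposition \ref{reduction}.}
We pass to the fourth tensor power of the system and attach a table of $R^4$ random numbers to each of its $p^4$ unknowns. A row of $M$ reads one entry from every table. The matrix is designed so that a factorization must remember the tables in the support of some solution, but may choose the solution.

In the dense case every solution involves at least $K^4$ tables. The counting in Theorem~\ref{warm} then forces size about $(K^4R^4)^{1/4}=KR$. In the sparse case there is a solution of product form. Its tables fit together into one four-dimensional array of side at most $kR$, and we show how to handle such an array at size $O(kR)$.

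\subsection{Proof of Proposition \ref{games}}

Following \cite{FKT}, we use a set system in which no linear combination of the sets and their complements gives the all-ones vector, unless it includes some set together with its complement. For exact solutions, singletons suffice.\footnote{Lemma 8 in the arXiv version of \cite{FKT} asserts that random subsets of a ground set $S$ keep every other $\ell$-sparse combination at squared distance $\Omega(|S|)$ from the all-ones vector. This seems too strong for large $\ell$: twice the average of $\ell$ random Boolean vectors is at expected squared distance $|S|/\ell$. We do not use that lemma.}
Take the ground set $\Sigma_2\cup\{*\}$. Let $\bv_\sigma$ be the indicator vector of $\{\sigma\}$, and put $\bar\bv_\sigma=\mathbf 1-\bv_\sigma$. Comparing coordinates shows that
\begin{equation}\label{useful}
\sum_{\sigma\in\Sigma_2}\alpha_\sigma\bar\bv_\sigma+\sum_{\sigma\in\Sigma_2}\beta_\sigma\bv_\sigma=\mathbf 1
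\quad\Longrightarrow\quad
\sum_\sigma\alpha_\sigma=1\ \text{ and }\ \beta_\sigma=\alpha_\sigma\text{ for all }\sigma .
\end{equation}

Discard isolated vertices. Introduce an unknown $w_{u,a}$ for each vertex $u$ and each of its labels $a$. For each edge $e=(u,u')$ impose
\[
\sum_{a\in\Sigma_1}w_{u,a}\bar\bv_{\pi_e(a)}+\sum_{\sigma\in\Sigma_2}w_{u',\sigma}\bv_\sigma=\mathbf 1 .
\]
Finally, replace each $w_{u,a}$ by $\deg(u)$ copies, with equations stating that the copies are equal. If $L_u=\{a:w_{u,a}\neq0\}$, then $\|\bw\|_0=\sum_{(u,u')\in E}(|L_u|+|L_{u'}|)$.

A labeling that satisfies every edge gives a Boolean solution with $2|E|=k$ nonzeros. Conversely, let $\bw$ be any real solution. By \eqref{useful}, each edge $e=(u,u')$ has a label $a\in L_u$ with $\pi_e(a)\in L_{u'}$. Label every vertex by a uniformly random member of its list. Then $e$ is satisfied with probability at least $1/(|L_u||L_{u'}|)\ge4/(|L_u|+|L_{u'}|)^2$. By convexity the game has value at least $4|E|^2/\|\bw\|_0^2$. If the value is at most $\epsilon$, it follows that $\|\bw\|_0\ge k/\sqrt\epsilon$. \qed

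\subsection{Proof of Proposition \ref{reduction}}

\subsubsection{Preliminaries}

We first collect the factorizations that we will need.

\begin{lemma}\label{facts}
\begin{enumerate}
\item[(a)] The PSD rank is subadditive, and does not increase when rows or columns are multiplied by nonnegative numbers. A nonnegative matrix with at most $m$ distinct rows has PSD rank at most $m$.
\item[(b)] If $\bff_x\in\R^m$ and each $P_y$ is PSD, then the matrix with entries $(\bff_x-\bff_y)^TP_y(\bff_x-\bff_y)$ has PSD rank at most $m+1$.
\item[(c)] If $\bff_x\in\R^{ab}$ and $P$ is PSD, then the matrix with entries $(\bff_x-\bff_y)^TP(\bff_x-\bff_y)$ has PSD rank at most $a+b$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use direct sums, scalar multiples and diagonal matrices, respectively. For (b), take $A_x=\binom{\bff_x}{1}\binom{\bff_x}{1}^T$ and $B_y=[\,I\ \ {-\bff_y}\,]^TP_y[\,I\ \ {-\bff_y}\,]$. For (c), arrange $P^{1/2}\bff_x$ as an $a\times b$ matrix $F_x$, and let
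\[
Y_x=\begin{bmatrix}F_x&I_a\end{bmatrix},\qquad Z_y=\begin{bmatrix}I_b\\-F_y\end{bmatrix}.
\]
Then $Y_xZ_y=F_x-F_y$. So the entry in question is $\|Y_xZ_y\|_F^2=\ip{Y_x^TY_x}{Z_yZ_y^T}$.
\end{proof}

The next lemma encodes the fourth tensor power of a linear system in a quadratic form with one negative direction.

\begin{lemma}\label{form}
Given a solvable system $C\bw=\bb$ in $p$ unknowns with $\bb\ne0$, one can compute in polynomial time a rational quadratic form $q$ on $\R^{[p]^4}$ and a rational $\mu\ge0$ such that:
\begin{enumerate}
\item[(a)] $q(\bxi)\ge-\mu\|\bxi\|^2$ for all $\bxi$.
\item[(b)] For each solution $\bw\in\{0,1\}^p$, the form $q(\bxi)+2\ip{\bw^{\otimes4}}{\bxi}^2$ is PSD.
\item[(c)] Suppose that every real solution has at least $K$ nonzeros. If $q\ge0$ on a linear subspace $\mathcal V$, then some $W\in\mathcal V^\perp$ has $\|W\|_0\ge K^4$.
\end{enumerate}
\end{lemma}

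\begin{proof}
Let $\mathcal A$ be the affine hull of all tensors $\bw^1\otimes\bw^2\otimes\bw^3\otimes\bw^4$ whose factors are solutions. It is enough to let the factors range over an affine basis of the solution set, so $\mathcal A$ can be computed in polynomial time. Write $\mathcal A=W_0+\mathcal K$, where $\mathcal K$ is a linear subspace and $W_0\perp\mathcal K$. Let $\Pi$ be the orthogonal projection onto $\mathcal K$, and define
\[
q(\bxi)=2p^4\|\Pi\bxi\|^2-\ip{W_0}{\bxi}^2,\qquad\mu=\|W_0\|^2 .
\]
Part (a) is the Cauchy--Schwarz inequality.

For (b), let $W=\bw^{\otimes4}$. Then $W_0=W-\Pi W$ and $\|W\|^2\le p^4$. Hence
\[
\ip{W_0}{\bxi}^2=\big(\ip W\bxi-\ip W{\Pi\bxi}\big)^2\le2\ip W\bxi^2+2p^4\|\Pi\bxi\|^2 .
\]

For (c), note that if $\bxi\in\mathcal V$ and $\Pi\bxi=0$, then $q(\bxi)\ge0$ forces $\ip{W_0}\bxi=0$. So on $\mathcal V$ the functional $\ip{W_0}{\cdot}$ factors through $\Pi$. That is, there is a $Z$ with $\ip{W_0}\bxi=\ip Z{\Pi\bxi}$ for all $\bxi\in\mathcal V$. The tensor $W=W_0-\Pi Z$ lies in both $\mathcal A$ and $\mathcal V^\perp$.

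It remains to show that every member of $\mathcal A$ has at least $K^4$ nonzeros. This is the usual argument for product codes. Let $\mathcal W$ be the linear span of the solutions, and put $\lambda(\bw)=\ip{\bb}{C\bw}/\|\bb\|^2$. Each $\bw\in\mathcal W$ satisfies $C\bw=\lambda(\bw)\bb$, so $\lambda(\bw)\ne0$ implies $\|\bw\|_0\ge K$. We claim that $\|W\|_0\ge K^j$ whenever $W\in\mathcal W^{\otimes j}$ and $\lambda^{\otimes j}(W)\ne0$. For $j>1$, the slices $W_1,\dots,W_p$ along the first index lie in $\mathcal W^{\otimes(j-1)}$. The vector $(\lambda^{\otimes(j-1)}(W_i))_{i\in[p]}$ lies in $\mathcal W$, and $\lambda$ does not vanish on it. So at least $K$ of its entries are nonzero, and by induction each of the corresponding slices has at least $K^{j-1}$ nonzeros. This proves the claim. Every $W\in\mathcal A$ lies in $\mathcal W^{\otimes4}$ and has $\lambda^{\otimes4}(W)=1$, so (c) follows.
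\end{proof}

Set
\[
s=16\lceil\log p\rceil+2,\qquad R=2^s,\qquad D=16s+p^4 .
\]
Since $p\ge2$, we have $R=p^{O(1)}$, $\sqrt R\ge2p^8$ and $D+2\le R$. We will use the following design, as in \cite{NW}.

\begin{lemma}\label{design}
In time $p^{O(1)}$ one can find sets $S_1,\dots,S_p\subseteq[4s]$, each of size $s$, with $|S_i\cap S_{i'}|\le s/2$ for $i\ne i'$.
\end{lemma}

\begin{proof}
Split $[4s]$ into $s$ groups of four, and consider the $4^s$ sets that contain one element of each group. By Hoeffding's inequality, the fraction of these sets that meet a given one in more than $s/2$ elements is at most $e^{-s/8}<1/p$. So $p$ sets can be chosen greedily.
\end{proof}

\subsubsection{Full Proof of Proposition \ref{reduction}}

Let $N=2^{16s}=R^{16}$. If the system has no real solution, output the $N\times N$ identity matrix, whose PSD rank is $N>KR$. Otherwise compute $q$ and $\mu$ by Lemma~\ref{form}.

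\medskip\noindent\textbf{Construction of $M$.}
Rows and columns are both indexed by the set $X$ of tuples $x=(x^1,x^2,x^3,x^4)$ with $x^j\in\{0,1\}^{4s}$. We call the restriction $x^j|_{S_i}\in\{0,1\}^s$ an \emph{address}.

Let $\Omega=[p]\times\{0,1\}^s$. The elements of $\Omega^4$ are \emph{cells}. For $I=(i_1,i_2,i_3,i_4)\in[p]^4$, \emph{table $I$} consists of the $R^4$ cells whose components begin with $i_1,i_2,i_3,i_4$. Each $x\in X$ selects one cell of each table, namely
\[
\cell(I,x)=\big((i_1,x^1|_{S_{i_1}}),\dots,(i_4,x^4|_{S_{i_4}})\big).
\]
For an array $H\in\R^{\Omega^4}$, define $\eta^H(x)\in\R^{[p]^4}$ by $\eta^H(x)_I=H[\cell(I,x)]$. This vector is linear in $H$. Put $\Lambda=192(pR)^9+\mu p^4$, and define
\begin{equation}\label{defM}
M_H(x,y)=\Lambda\|x-y\|^2+q\big(\eta^H(x)-\eta^H(y)\big).
\end{equation}
Equivalently, $M_H(x,y)=Q(\bz^H_x-\bz^H_y)$, where $\bz_x^H=(x,\eta^H(x))\in\R^D$ and $Q(x,\bxi)=\Lambda\|x\|^2+q(\bxi)$.

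The reduction outputs $M=M_H$ for a random $H$ with entries in $[0,1]$, whose distribution is specified at the end of the proof. Any such matrix is nonnegative. Its diagonal is zero, and off the diagonal the first term of \eqref{defM} is at least $\Lambda$, while the second is at least $-\mu p^4$ by Lemma~\ref{form}(a).

\medskip\noindent\textbf{Analysis of $M$.}

\begin{lemma}\label{complete}
If the system is sparse, then $\psd(M_H)\le49kR$ for every $H\in[0,1]^{\Omega^4}$.
\end{lemma}

\begin{proof}
Let $\bw$ be a Boolean solution whose support $T$ has size $t$, where $1\le t\le k$. Put $m=tR$, and define
\begin{gather*}
\psi(x)=\ip{\bw^{\otimes4}}{\eta^H(x)}\in[0,t^4],\qquad\Delta(x,y)=\psi(x)-\psi(y),\\
h(x,y)=\sum_{j=1}^4\sum_{i\in T}\big\|x^j|_{S_i}-y^j|_{S_i}\big\|^2 .
\end{gather*}

\begin{sublemma}\label{lookup}
Each of the matrices $E_\pm=96m^4h\pm\Delta$ has a PSD factorization of size $12m$.
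\end{sublemma}

\begin{proof}
Let $\bu^j_x\in\{0,1\}^m$ be indexed by $T\times\{0,1\}^s$, with ones at the $t$ positions $(i,x^j|_{S_i})$, $i\in T$. Define
\[
\bu_x=(\bu_x^1,\bu_x^2,\bu_x^3,\bu_x^4)\in\R^{4m},\qquad
\bU_x=(\bu_x^1\otimes\bu_x^2,\ \bu_x^3\otimes\bu_x^4)\in\R^{2m^2}.
\]
The norms $\|\bu_x\|=2\sqrt t$ and $\|\bU_x\|=\sqrt2\,t$ do not depend on $x$.

We use one identity twice. Let $G$ be symmetric with $\|G\|\le c$, and put $P=G+cI$. Then $P$ is PSD, $\|P\|\le2c$, and whenever $\|\bff\|=\|\bff'\|$,
\begin{equation}\label{peel}
\bff^TG\bff-\bff'^TG\bff'=(\bff-\bff')^TP(\bff-\bff')+\ip{2P\bff'}{\bff-\bff'} .
\end{equation}

\emph{Step 1.} The function $\psi(x)$ is a bilinear form in the two halves of $\bU_x$. Its coefficient matrix is $m^2\times m^2$ and consists of entries of $H$. Hence $\pm\psi(x)=\bU_x^TG\bU_x$ for a symmetric $G$ with $\|G\|\le m^2$. By \eqref{peel},
\[
\pm\Delta(x,y)=M_1(x,y)+\ip{\bg_y}{\bU_x-\bU_y},\qquad\|\bg_y\|\le4m^2\cdot\sqrt2\,t\le6m^3 .
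\]
Here $\psd(M_1)\le3m$, by Lemma~\ref{facts}(c) with $a=m$ and $b=2m$.

\emph{Step 2.} For fixed $y$, the map
\[
(\bu^1,\bu^2,\bu^3,\bu^4)\mapsto\ip{\bg_y}{(\bu^1\otimes\bu^2,\ \bu^3\otimes\bu^4)}
\]
is a quadratic form on $\R^{4m}$. Its absolute value on unit vectors is at most $6m^3$. Applying \eqref{peel} to this form gives
\[
\ip{\bg_y}{\bU_x-\bU_y}=M_2(x,y)+\ip{\bg'_y}{\bu_x-\bu_y},\qquad\|\bg_y'\|\le24m^3\cdot2\sqrt t\le48m^4 .
\]
Here $\psd(M_2)\le4m+1$, by Lemma~\ref{facts}(b).

\emph{Step 3.} What remains of $E_\pm$ is the sum, over the $4t$ pairs $(j,i)\in[4]\times T$, of the matrices with entries
\[
96m^4\big\|x^j|_{S_i}-y^j|_{S_i}\big\|^2+\bg'_y[j,i,x^j|_{S_i}]-\bg'_y[j,i,y^j|_{S_i}] .
\]
Such an entry is zero if the two addresses agree. Otherwise it is at least $96m^4-2\|\bg_y'\|\ge0$. It depends on $x$ only through one address, so each of these matrices has at most $R$ distinct rows. By Lemma~\ref{facts}(a), their sum has PSD rank at most $4tR=4m$.

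The three sizes add up to $11m+1\le12m$.
\end{proof}

We now pass from $\Delta$ to $\Delta^2$. With products taken entrywise,
\begin{equation}\label{square}
192\,t^4m^4h-2\Delta^2=(t^4-\Delta)E_++(t^4+\Delta)E_- .
\end{equation}
We have $t^4-\Delta(x,y)=(t^4-\psi(x))+\psi(y)$, which is a nonnegative function of $x$ plus a nonnegative function of $y$. The same holds for $t^4+\Delta$. So the right side of \eqref{square} is a sum of four rescaled copies of $E_\pm$, and has PSD rank at most $48m$.

Subtracting the left side of \eqref{square} from $M_H$ leaves
\[
\Big[\Lambda\|x-y\|^2-192\,t^4m^4h(x,y)\Big]+\Big[q(\bxi)+2\ip{\bw^{\otimes4}}{\bxi}^2\Big],
\qquad\bxi=\eta^H(x)-\eta^H(y).
\]
Each bit of $x-y$ is counted at most $t$ times in $h$, and $192t^5m^4\le\Lambda$. So the first bracket is a PSD quadratic form in $x-y$. The second is a PSD form in $\bxi$, by Lemma~\ref{form}(b). The remainder is thus a PSD form in $\bz^H_x-\bz^H_y$, and by Lemma~\ref{facts}(b) it has PSD rank at most $D+1\le R\le m$. In total, $\psd(M_H)\le49m\le49kR$.
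\end{proof}

For the dense case, put $r=KR$ and
\[
\mathcal S=\{H\in\R^{\Omega^4}:M_H\text{ has a PSD factorization of size }r\}.
\]
A smaller factorization can be padded with zeros, so $\mathcal S$ contains every $H$ with $\psd(M_H)\le r$.

\begin{lemma}\label{sound}
If the system is dense, then $\mathcal S$ has empty interior.
\end{lemma}

\begin{proof}
We first show that a subspace that holds a combination of many selected cells, for every $x$, must have large dimension. Write $\be_\omega$ for the unit vector of a cell $\omega$.

\begin{sublemma}\label{rank}
Let $\mathcal U\subseteq\R^{\Omega^4}$ be a linear subspace. Suppose that for each $x\in X$ it contains a vector
\[
\bff(x)=\sum_{I\in[p]^4}W_I(x)\,\be_{\cell(I,x)}\qquad\text{with}\qquad\|W(x)\|_0\ge K^4 .
\]
Then $\dim\mathcal U\ge r^4/2$.
\end{sublemma}

\begin{proof}
Let $\theta_I$ be the fraction of $x\in X$ with $W_I(x)\ne0$, so that $\sum_I\theta_I\ge K^4$. Let $\mathcal U_I$ consist of the vectors in $\mathcal U$ that are supported on table $I$.

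Fix $I=(i_1,\dots,i_4)$. Partition $X$ into subcubes by fixing, for each $j$, the bits of $x^j$ outside $S_{i_j}$. On each subcube, the map $x\mapsto\cell(I,x)$ is a bijection onto table $I$. By averaging, some subcube contains at least $\theta_IR^4$ points with $W_I(x)\ne0$. The vectors $\bff(x)$ of these points are linearly independent, because each has exactly one nonzero entry in table $I$, and these entries lie in distinct cells.

Now consider $I'\ne I$, and choose $j$ with $i'_j\neq i_j$. By Lemma~\ref{design}, the address $x^j|_{S_{i'_j}}$ takes at most $\sqrt R$ values on the subcube. So $\cell(I',x)$ takes at most $R^{7/2}$ values there. Outside table $I$, our vectors are therefore all supported on one set of at most $p^4R^{7/2}$ cells. Requiring those coordinates to vanish in their span gives
\[
\dim\mathcal U_I\ge\theta_IR^4-p^4R^{7/2}.
\]
The tables are disjoint, so the sum of the $\mathcal U_I$ is direct. Since $\sqrt R\ge2p^8$,
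\[
\dim\mathcal U\ge K^4R^4-p^8R^{7/2}\ge K^4R^4-R^4/2\ge r^4/2 .\qedhere
\]
\end{proof}

We use the notion of serving from the proof of Theorem~\ref{warm}, now for the form $Q$ of our construction. The subspaces $L$ live in a space of dimension
\[
\nu=D+2+\frac{r(r+1)}2\le\frac{r^2}2+\frac{3r}2\le0.6\,r^2 .
\]
Represent each $L$ by its orthogonal projection, a point of $\R^{\nu^2}$. The set
\[
\mathcal Z=\{(H,L):L\text{ serves }\bz^H_x\text{ for every }x\in X\}
\]
is semialgebraic. By fact (i), its projection to the first factor contains $\mathcal S$.

Suppose that $\mathcal S$ has an interior point. Then $\dim\mathcal Z\ge|\Omega|^4$. By (A2) in Appendix~\ref{app}, there is an $L$ whose fiber $\mathcal F=\{H:(H,L)\in\mathcal Z\}$ is nonempty and has dimension at least $|\Omega|^4-\nu^2$. By (A1), $\mathcal F$ contains a smooth manifold of the same dimension as $\mathcal F$. Let $\mathcal T$ be the tangent space to this manifold at a point $H_0$. Then
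\begin{equation}\label{small}
\dim\mathcal T^\perp\le\nu^2\le0.36\,r^4 .
\end{equation}

For $H\in\mathcal F$ and $x\in X$, the subspace $L$ serves both $\bz_x^H$ and $\bz_x^{H_0}$. These two points have the same first component $x$. So fact (ii) gives
\[
0\le Q(\bz_x^H-\bz_x^{H_0})=q\big(\eta^{H-H_0}(x)\big).
\]
Every $J\in\mathcal T$ is a limit of multiples of such differences $H-H_0$. Since $q$ is continuous and homogeneous of degree two, $q(\eta^J(x))\ge0$ for all $J\in\mathcal T$.

Thus $q$ is nonnegative on the linear subspace $\{\eta^J(x):J\in\mathcal T\}$. By Lemma~\ref{form}(c), there is a tensor $W(x)$ with at least $K^4$ nonzeros such that
\[
\sum_IW_I(x)\,J[\cell(I,x)]=0\qquad\text{for all }J\in\mathcal T .
\]
In other words, $\sum_IW_I(x)\be_{\cell(I,x)}\in\mathcal T^\perp$. This holds for every $x$, so Sublemma~\ref{rank} gives $\dim\mathcal T^\perp\ge r^4/2$, contradicting \eqref{small}.
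\end{proof}

\medskip\noindent\textbf{Choice of $H$.}
Write the factors as $A_x=Y_xY_x^T$ and $B_y=Z_yZ_y^T$ with $r\times r$ matrices $Y_x,Z_y$. Then $\mathcal S$ is defined by $N^2$ polynomial equations of degree at most $4$, with $|\Omega|^4$ free variables and $2Nr^2$ existentially quantified ones. All of these counts are $p^{O(1)}$. By (A3), $\mathcal S$ has a quantifier-free description by polynomials whose degrees sum to at most $2^\beta$, where $\beta$ is a fixed polynomial in $p$. Let $F$ be the product of those polynomials that are not identically zero.

Near a point at which $F\neq0$, all the polynomials in the description have constant sign. If such a point were in $\mathcal S$, it would be an interior point. So in the dense case Lemma~\ref{sound} shows that $F$ vanishes on $\mathcal S$.

The reduction draws the entries of $H$ independently and uniformly from $\{j/2^{\beta+7}:0\le j<2^{\beta+7}\}$. It never computes $F$. By the Schwartz--Zippel lemma, $F(H)=0$ with probability at most $2^{-7}$. Hence in the dense case $\psd(M_H)>KR$ with probability at least $0.99$. The sparse case is Lemma~\ref{complete}. The entries of $M_H$ have polynomially many bits and are computed in polynomial time. This completes the proof of Proposition~\ref{reduction}. \qed

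\section{The Quantum Problem}

\subsection{Motivation and Prior Work}

Two parties who cannot communicate can produce correlated outputs only by sharing a resource in advance. The quantity $\QC(\mathcal D)$ is the size of the smallest quantum state that suffices. In particular, it is the strongest lower bound on the size of the parties' systems that an observer could infer from $\mathcal D$ alone.

Let $\psd^{\mathbb C}$ be defined like $\psd$, but with Hermitian factors. Jain, Shi, Wei and Zhang \cite{JSWZ} proved that
\begin{equation}\label{jswz}
\QC(\mathcal D)=\big\lceil\log\psd^{\mathbb C}(\mathcal D)\big\rceil ,
\end{equation}
where $\mathcal D$ is viewed as a matrix of probabilities. A constant-factor approximation of the PSD rank would thus determine $\QC(\mathcal D)$ to within a constant number of qubits. Theorem~\ref{quantum} says that the uncertainty is instead nearly the whole range $0\le\QC(\mathcal D)\le\lceil\log N\rceil$, up to an arbitrarily small loss in the exponent of $\log N$.

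\subsection{Proof of Theorem \ref{quantum}}

Let $M$ be a nonzero nonnegative matrix, and divide it by the sum of its entries to obtain $\mathcal D$. Replacing each Hermitian factor by its real representation shows that
\[
\psd^{\mathbb C}(\mathcal D)\le\psd(M)\le2\psd^{\mathbb C}(\mathcal D).
\]
By \eqref{jswz}, $|\QC(\mathcal D)-\log\psd(M)|\le1$.

Suppose that $\ell$ estimates $\QC(\mathcal D)$ within additive error $a$. Then $\rho=2^{\lceil\ell+a\rceil+1}$ satisfies
\[
\psd(M)\le\rho\le2^{2a+3}\psd(M).
\]
For $a=\log^{1-\delta}N$ with $0<\delta<1$, the factor is at most $2^{\log^{1-\delta/2}N}$ when $N$ is large, which contradicts Theorem~\ref{main}. For $a=c\log\log N$ it is $8(\log N)^{2c}$, which contradicts Theorem~\ref{poly}. \qed

\appendix
\section{Facts from Real Algebraic Geometry}\label{app}

A subset of $\R^a$ is \emph{semialgebraic} if it is a finite Boolean combination of sets defined by polynomial inequalities. We use the following standard facts.

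\begin{enumerate}
\item[(A1)] Every set defined by a first-order formula over the reals is semialgebraic. A semialgebraic set is a finite union of smooth submanifolds, and its dimension is the largest of their dimensions. Projection does not increase dimension. A semialgebraic subset of $\R^a$ has dimension $a$ if it has an interior point, and has smaller dimension and measure zero otherwise \cite[Chapter 2]{BCR}.

\item[(A2)] Let $\mathcal Z\subseteq\R^a\times\R^b$ be semialgebraic. If every fiber $\{H\in\R^a:(H,L)\in\mathcal Z\}$, for $L\in\R^b$, has dimension at most $e$, then $\dim\mathcal Z\le b+e$ \cite[Chapter 4]{vdD}.

\item[(A3)] Let a subset of $\R^a$ be defined by a formula with one block of $b$ existential quantifiers and $m$ real polynomials of degree at most $4$. Then it is defined by a quantifier-free formula with at most $(4m)^{O(ab)}$ polynomials, each of degree at most $(4m)^{O(b)}$. The implied constants are absolute \cite{Ren}.
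\end{enumerate}

\end{document}
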